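\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,a4,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\jd}{\langle d\rangle}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Reconstruction of a Riemannian manifold]{Reconstruction in the anisotropic Calder\'on problem on arbitrary smooth manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We reconstruct a smooth compact connected Riemannian manifold of dimension $\ge 3$, up to isometry, from the Dirichlet--to--Neumann map on any nonempty open subset of its boundary. Nothing is assumed about the topology, the conformal class, or the geodesic flow. The manifold is built by repeating a local continuation step. This step is an iteration which starts from the Euclidean metric, solves only convex problems, and reaches accuracy $\varepsilon$ after $\cO(\log\log(1/\varepsilon))$ semidefinite programs of size polynomial in $1/\varepsilon$. Its convergence rests on a Carleman estimate for families of functionals on harmonic functions, with a weight built from the distance function of a negatively curved metric in the conformal class. The recent uniqueness theorem for smooth metrics is not used, and follows as a consequence.
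\end{abstract}

\maketitle

\section{Introduction and statement of results}

Throughout the paper $(M,g)$ is a smooth compact connected Riemannian manifold with nonempty boundary, of dimension $n\ge3$, and $\Gamma\subset\p M$ is open and nonempty. For $f\in C_0^\infty(\Gamma)$ let $u_f$ solve
\[
\begin{cases}
\Delta_g u_f=0&\text{in}\quad M^{\mathrm{int}},\\
u_f|_{\p M}=f.
\end{cases}
\]
The Dirichlet--to--Neumann map on $\Gamma$ is the bilinear form
\[
\langle\Lambda_g^\Gamma f,k\rangle=\int_M\langle du_f,du_k\rangle_g\,dV_g,\qquad f,k\in C_0^\infty(\Gamma).
\]
It is unchanged by isometries fixing $\Gamma$. The anisotropic Calder\'on problem has two parts: to decide whether $\Lambda_g^\Gamma$ determines $(M,g)$ up to such an isometry, and to find a procedure which produces $(M,g)$ from $\Lambda_g^\Gamma$.

Uniqueness was proved for real-analytic metrics in \cite{LeeU,LU,LTU}. In \cite{DKSU,DKLS} it was proved within a given conformal class, for conformally transversally anisotropic (CTA) manifolds whose transversal ray transform is injective. Local rigidity of Euclidean and conformally Euclidean metrics is shown in \cite{Lin,MS}. Uniqueness for all smooth metrics and all $\Gamma$ was recently obtained in \cite{OAI}, see also \cite{CO}. That proof compares two metrics with the same data, and does not say how to find either of them.

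Reconstruction procedures for non-analytic coefficients in dimension $n\ge3$ go back to \cite{Nachman,Novikov}, where the background is Euclidean, and to \cite{NS} for partial data. They were extended in \cite{KSU} to CTA manifolds with simple transversal manifold. Feizmohammadi, Krupchyk, Oksanen and Uhlmann \cite{FKOU} treated all CTA manifolds whose transversal ray transform can be inverted constructively. In each of these works the conformal class is given and admits a limiting Carleman weight, and the unknown is a scalar function. For surfaces, a reconstruction of the conformal class is given in \cite{Belishev}.

Our main result is a reconstruction of the whole manifold, without geometric assumptions.

\begin{thm}\label{thm_global}
From $\Gamma$ and $\Lambda_g^\Gamma$ one can construct $(M,g)$, up to an isometry fixing $\Gamma$. Each compact subset of $M^{\mathrm{int}}$ is obtained, after the determination of the Taylor series of $g$ on $\Gamma$, by finitely many applications of the iteration in Theorem \ref{thm_local} below. The data for each application are found by solving linear problems.
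\end{thm}

A uniqueness theorem always allows one to search through all metrics for one that fits the data. The content of Theorem \ref{thm_global} is therefore in the iteration, which involves no such search and no nonconvex minimization. To state its properties we need two definitions. Let $B_t\subset\R^n$ be the ball of radius $t$ about the origin, $S$ the unit ball about $(5,0,\dots,0)$, $e$ the Euclidean metric, and $G_e$ the Newtonian kernel. We fix $m=(n+4)^2$.

\begin{defn}
Let $g$ be a smooth metric on $B_{10}$, and let $G(x,y)$ be a symmetric fundamental solution of $-\Delta_g$ there. The pair $(g,G)$ is called $\delta$--flat if the coordinate functions are harmonic, $g(0)=e$, and
\[
\|g-e\|_{C^{m+2}(B_{10})}\le\delta,\qquad |G(x,y)-G_e(x,y)|\le\delta|x-y|^{2-n}.
\]
\end{defn}

Any smooth metric and its Green function become $\delta$--flat near an interior point, after a dilation of harmonic coordinates.

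\begin{defn}
A semidefinite program of size $k$ is the problem of finding a positive semidefinite matrix $\mathcal Q$ of order at most $k$, subject to at most $k$ constraints. Each constraint requires a symmetric matrix of order at most $k$, depending affinely on $\mathcal Q$, to be positive semidefinite.
\end{defn}

The local result is as follows.

\begin{thm}\label{thm_local}
There are $\delta>0$, $1<r<r'<2$ and $C>0$, depending only on $n$, with the following property. Let $(g,G)$ be $\delta$--flat, and suppose that $g$ is given on $B_r\cup S$ and $G$ is given on $(B_r\cup S)^2$. Set
\[
a=\frac{n\,g^{-1}}{\tr g^{-1}},\qquad \kappa_N=\Big(1+\frac1{2n}\Big)^N.
\]
Then one can construct matrix functions $a_1=I,a_2,a_3,\dots$ such that
\[
|a_N-a|\le e^{-\kappa_N/C}\quad\text{on}\quad B_{r'}\setminus B_r .
\]
The function $a_{N+1}$ is obtained by linear least squares from an arbitrary solution of a solvable semidefinite program of size $e^{C\kappa_N}$, whose coefficients are explicit in terms of $a_N$ and the data. The metric $g$ on $B_{r'}$ is obtained from $a$ by integration.
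\end{thm}

\begin{rem}
Accuracy $\varepsilon$ thus takes $\cO(\log\log(1/\varepsilon))$ programs of size $\cO(\varepsilon^{-C^2})$. For comparison, an $\varepsilon$--net in a ball of $C^{m+2}$ has exponentially many elements in a power of $1/\varepsilon$.
\end{rem}

\begin{rem}
The proof of convergence involves only one metric. Applying it to two manifolds with the same data gives a new proof of the uniqueness theorem of \cite{OAI}.
\end{rem}

The procedures of \cite{Nachman,NS,KSU,FKOU} recover boundary traces of complex geometric optics solutions from a linear integral equation. This equation is written in terms of the background metric, which here is the unknown. We work instead with a sequence of harmonic functions $u_j$, analogous to the powers $z^j$ in a Laurent series, which are known on the inner part of an annulus. If $|a_N-a|\le\epsilon(y)$, then every linear combination $u$ of the $u_j$ satisfies
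\[
|a_N:\p^2u|\le\epsilon(y)|\p^2u|
\]
on the whole annulus. These inequalities no longer contain $a$. They are quadratic and nonconvex in $(u_j)$, but become linear in a Gram matrix if the $u_j$ are allowed to be vector valued. We prove that every solution of a discrete version of the relaxed problem determines $a$ with error $\cO(\epsilon^{1+1/n})$.

The difficulty is that a relaxed solution satisfies no scalar equation, so that the usual unique continuation theorems do not apply to it. We regard its value at $y$ as a functional on harmonic functions, measure it in a norm concentrated at $y$, and prove a Carleman estimate for these moving norms. The weight comes from two geometric facts. Locally, every metric is conformal to negatively curved metrics with arbitrarily steep conformal factors. In negative curvature, the distance is a convex function of the pair of points.

Several ideas are borrowed. From \cite{OAI} we take the use of localized functionals which reproduce affine functions in harmonic coordinates, and the resulting improvement of the error by Taylor expansion and interpolation. There the functionals come from a mixed Green kernel of two metrics, continued by common basis methods and estimated with spherical harmonics. The duality argument in Section \ref{sec_Carleman} is modelled on \cite{Berndtsson} and \cite[Section 2]{FKOU}. The gluing uses the embeddings of \cite{LTU,LLS}, and layer stripping goes back to \cite{SCII}. Passing to Gram matrices is a standard device, see \cite{CSV}. For scalar coefficients, convex formulations of the Calder\'on problem appear in \cite{Harrach} with finitely many unknowns, in \cite{APS} under a source condition, and in \cite{KLZ} for a truncated model. Iterations based on Carleman estimates are used for waves in \cite{BBE}.

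The results concern exact data. The bound on the size applies to a single local step, and we do not study the propagation of errors from one step to the next. As with complex geometric optics, the global procedure has a small parameter whose admissible size depends on the unknown.

Section \ref{sec_Carleman} contains the Carleman estimate. Theorems \ref{thm_local} and \ref{thm_global} are proved in Sections \ref{sec_local} and \ref{sec_global}. Appendix \ref{app} gives the required estimates for the distance function. All functions are real.

\section{A Carleman estimate for functionals on harmonic functions}\label{sec_Carleman}

Let $\|g-e\|_{C^{m+2}(B_{10})}\le\delta$ with $\delta$ small. Let $D=\{1<|x|<2\}$, and fix a concentric annulus $\Omega\Subset D$ and a number $b\in(1,2)$. There will be three parameters $\kappa,\lambda,T\ge1$. We fix $\lambda$ large in the proof of Proposition \ref{prop_two}, and $T$ is large depending on $\lambda$. \emph{No constant or threshold depends on $\kappa$.} The constants $C,c>0$ are independent of $g$ and $T$, and also of $\lambda$ until it is fixed.

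\subsection{The weight}
The inversion $z=x/|x|^2$ takes $|x|^{-4}e$ to $e$. It takes $|x|^{-4}g$ to a metric on $\{1/3\le|z|\le2\}$, which we extend to a metric $g_0$ on $\{|z|\le2\}$ with $\|g_0-e\|_{C^{m+2}}\le C\delta$. In this way $D$ is regarded as a subset of $\{|z|<1\}$. Define $\varphi>0$ by
\begin{equation}\label{eq_phi}
\frac\varphi\kappa-\frac1\varphi=b^2|z|^2-1 .
\end{equation}
Then $\varphi\ge1/2$, and $\varphi$ is a convex function of $|z|^2$ with derivative $b^2/(\kappa^{-1}+\varphi^{-2})\ge1/5$. Hence
\begin{equation}\label{eq_phi2}
\Hess_{g_0}\varphi\ge\tfrac13g_0,\qquad|\p^\alpha\varphi|\le C_\alpha\varphi^{|\alpha|+1}.
\end{equation}
We set
\[
\rho=Te^{\varphi},\qquad\widehat g=\rho^2g_0,\qquad\ell=\rho^{99/100}.
\]
Until the end of the proof of Proposition \ref{prop_two}, all geometric notions, including $\nabla$, $\Delta$ and integrals, refer to $\widehat g$ unless indicated otherwise.

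The sectional curvature of a plane with $g_0$--orthonormal basis $e_1,e_2$ is
\begin{equation}\label{eq_curv}
\rho^{-2}\Big(K_{g_0}-|d\varphi|_{g_0}^2+\sum_{i=1}^2\big((e_i\varphi)^2-\Hess_{g_0}\varphi(e_i,e_i)\big)\Big)\le-\tfrac12\rho^{-2}.
\end{equation}
A geodesic parametrized by $g_0$--arclength has $g_0$--acceleration $(\nabla_{g_0}\varphi)^\perp$, so the second derivative of $|z|^2$ along it is at least $1$. Thus the balls $\{|z|\le t\}$ are strictly convex, and along any unit speed geodesic
\begin{equation}\label{eq_length}
\int\rho^{-1}\,dt\le C.
\end{equation}
By the Cartan--Hadamard theorem, two points $x,y$ are joined by a unique geodesic, and the square of their distance $d=d(x,y)$ is smooth.

The function $\ell$ is a local length scale. By \eqref{eq_phi2} we have $|\nabla\ell|\le1/2$ for large $T$. Moreover, on the ball of radius $10\ell(z)$ about a point with $|z|\le1$, the function $\rho$ is comparable to $\rho(z)$, and in dilated coordinates $\ell(z)^{-2}\widehat g$ is close to $e$ in $C^m$.

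On $D$ we have $\widehat g=\varrho^2g$ with $\varrho=\rho|x|^{-2}$. With $q=-\varrho^{n/2-1}\Delta\varrho^{1-n/2}$ it follows that
\begin{equation}\label{eq_conf}
(\Delta+q)(\varrho^{1-n/2}u)=\varrho^{-1-n/2}\Delta_gu,\qquad|q|+\ell|\nabla q|\le C\ell^{-2}.
\end{equation}

Our weight is the smooth function
\[
\psi(x,y)=\lambda\psi_1(x,y)=F(d),\qquad F(d)=\lambda\int_0^d\arctan t\,dt.
\]
With $\jd=(1+d^2)^{1/2}$ we have $F''=\lambda\jd^{-2}\le F'/d$ and $F'''\le0$. We write $\rho_x=\rho(x)$, and similarly for other functions, and put
\[
\gamma_x=\frac{\rho_x^{-2}}{\jd^{-1}+\ell_x^{-1}},\qquad\gamma_y=\frac{\rho_y^{-2}}{\jd^{-1}+\ell_y^{-1}},\qquad f=F''+(n-1)\frac{F'}d .
\]
Let $\Box=\Delta_x-\Delta_y$, and let $\pi$ be the parallel transport from $y$ to $x$. The next lemma is proved in Appendix \ref{app}.

\begin{lem}\label{lem_dist}
For $x,y\in D$ we have $|\nabla\psi_1|+|\nabla^2\psi_1|\le C$, and the following hold.
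\begin{itemize}
\item[(i)] For a tangent vector $Y=(Y_x,Y_y)$,
\begin{align*}
\Hess\psi(Y,Y)&\ge F''|Y_x-\pi Y_y|^2,\\
\Hess\psi(Y,Y)&\ge c\gamma_x|\nabla_x\psi_1\wedge Y_x|^2+c\gamma_y|\nabla_y\psi_1\wedge Y_y|^2.
\end{align*}
\item[(ii)] If $d\le\ell_y$, then
\begin{gather*}
|\nabla(\Delta_x\psi-f(d))|\le C\lambda\ell_y^{-2},\qquad|\Delta_x^2\psi|\le C\lambda\jd^{-2},\\
|\nabla\Box\psi|+|\nabla^2\Box\psi|\le C\lambda\jd\ell_y^{-3}.
\end{gather*}
\item[(iii)] If $d\ge\ell_y$ and $j+k\in\{3,4\}$, then $|\nabla_x^j\nabla_y^k\psi_1|$ is bounded by $C\rho_x^{-3/2}$ if $k=0$, by $C\rho_y^{-3/2}$ if $j=0$, and by $C(\rho_x\rho_y)^{-3/4}$ otherwise.
\end{itemize}
\end{lem}

\subsection{An estimate in two variables}
On $D\times\Omega$ consider the commuting operators
\begin{align*}
P&=e^{-\psi}(\Delta_x+q_x)e^{\psi}=\Delta_x+F'^2+q_x+L_x,\\
Q&=e^{-\psi}(\Delta_y+q_y)e^{\psi}=\Delta_y+F'^2+q_y+L_y.
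\end{align*}
Here $L_x=2\nabla_x\psi\cdot\nabla_x+\Delta_x\psi$ and $L_y=2\nabla_y\psi\cdot\nabla_y+\Delta_y\psi$ are their antisymmetric parts.

\begin{prop}\label{prop_two}
One can fix $\lambda$ so that for all large $T$, all $w\in C_0^\infty(D\times\Omega)$, and all $v\in C_0^\infty(\Omega;L^2(D))$ with $Pv=0$,
\[
\int_{D\times\Omega}\rho_y^{-2}\big(v^2+|\nabla_yv|^2+|\nabla_y^2v|^2\big)\le C\|P^*w+Q^*v\|_{L^2(D\times\Omega)}^2 .
\]
\end{prop}

\begin{proof}
By ellipticity $v$ is smooth in $D\times\Omega$. It satisfies no boundary condition on $\p D$, so we integrate by parts in $x$ only against $w$ or a cutoff. For large $T$, the set $\{d\le2,\ y\in\Omega\}$ stays away from $\p D$. Put
\begin{gather*}
H=P^*w+Q^*v,\qquad\sigma=w+v,\qquad Y=(\nabla_xw,\nabla_yv),\\
E=\int\gamma_x(w^2+|\nabla_xw|^2)+\gamma_y(v^2+|\nabla_yv|^2).
\end{gather*}

\emph{Step 1: an identity.} The usual commutator computation gives
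\begin{multline*}
\|P^*w\|^2=\|Pw\|^2+8\int\nabla_x^2\psi(\nabla_xw,\nabla_xw)\\
+\int\big(8F''F'^2-2\Delta_x^2\psi+4\nabla_x\psi\cdot\nabla q_x\big)w^2,
\end{multline*}
and likewise for $\|Q^*v\|^2$. Since $Pv=0$ and $[P,Q]=0$, we have $2(P^*w,Q^*v)=-4(w,[P,L_y]v)$. From $|\nabla_x\psi|=|\nabla_y\psi|=F'$ we get
\[
[F'^2,L_y]=-4F''F'^2,\qquad[L_x,L_y]=2F''(L_y-L_x).
\]
For the second formula, note that the bracket of the fields $\nabla_x\psi$ and $\nabla_y\psi$ is $F''(\nabla_y\psi-\nabla_x\psi)$, and that both sides are antisymmetric because this field annihilates $d$. Integration by parts gives
\begin{multline*}
-(w,[\Delta_x,L_y]v)=\int4\nabla_x\nabla_y\psi(\nabla_xw,\nabla_yv)+vw\,\Delta_x\Delta_y\psi\\
+2\int v\,\nabla_xw\cdot\nabla_x\Delta_y\psi+w\,\nabla_yv\cdot\nabla_y\Delta_x\psi
\end{multline*}
and
\[
(w,F''(L_x-L_y)v)=-(F''\sigma,L_xw+L_yv)-\int F'F'''\sigma^2 .
\]
As $2(L_xw+L_yv)=Pw+Qv-H$, we arrive at
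\begin{equation}\label{eq_identity}
\begin{aligned}
\|H\|^2={}&\|Pw\|^2+\|Qv\|^2+8\int\Hess\psi(Y,Y)+\int\mathcal R\\
&+8\int(F''F'^2-F'F''')\sigma^2-4(F''\sigma,Pw+Qv-H),
\end{aligned}
\end{equation}
where
\begin{align*}
\mathcal R={}&8Y\cdot(w\nabla\Delta_x\psi+v\nabla\Delta_y\psi)+2(w^2\Delta_x^2\psi+2vw\Delta_x\Delta_y\psi+v^2\Delta_y^2\psi)\\
&+4w^2\nabla_x\psi\cdot\nabla q_x+4v^2\nabla_y\psi\cdot\nabla q_y .
\end{align*}
Here we have used $-2\int w^2\Delta_x^2\psi=\int8w\nabla_xw\cdot\nabla_x\Delta_x\psi+2w^2\Delta_x^2\psi$ and the same identity for $v$.

\emph{Step 2: the remainder.} Where $d\le\ell_y$, we write the first line of $\mathcal R$ as
\[
8\sigma Y\cdot\nabla\Delta_x\psi+2\sigma^2\Delta_x^2\psi-8vY\cdot\nabla\Box\psi-4\sigma v\Delta_x\Box\psi+2v^2\Box^2\psi .
\]
We apply Lemma \ref{lem_dist} (ii), together with $|f'|\le C\lambda\jd^{-2}$, $|Y\cdot\nabla d|\le|Y_x-\pi Y_y|$, and
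\[
\ell_y^{-2}|\sigma||Y|\le\jd^{-2}\sigma^2+C\jd\ell_y^{-3}|Y|^2.
\]
In this region $\jd\ell_y^{-3}\le CT^{-1/4}\min(\gamma_x,\gamma_y)$. Where $d\ge\ell_y$, we have $\ell_x\le2d$, so that $\rho_x^{-3/2}\le CT^{-1/4}\gamma_x$ and $\rho_y^{-3/2}\le CT^{-1/4}\gamma_y$, and we apply part (iii). The terms with $q$ are estimated by \eqref{eq_conf}. In view of part (i), the result is
\begin{equation}\label{eq_R}
\int|\mathcal R|\le\int\Hess\psi(Y,Y)+C\lambda\int\jd^{-2}\sigma^2+C\lambda T^{-1/4}E .
\end{equation}

\emph{Step 3: control of $\sigma$.} Let $0\le\chi(d)\le1$ be a cutoff equal to $1$ for $d\le1$ and supported in $d<2$, and let $\beta=\chi F''$. Since $Pw=P\sigma$,
\[
-(\beta\sigma,Pw)\ge\int\beta(|\nabla_x\sigma|^2-F'^2\sigma^2)-C\int_{d\le2}(\lambda+\lambda^2d^2)\sigma^2.
\]
Expanding $\int\beta|\nabla_x\sigma+\sigma\nabla_x\psi|^2\ge0$, we also have
\[
\int\beta(|\nabla_x\sigma|^2+F'^2\sigma^2)\ge\int\dv_x(\beta\nabla_x\psi)\sigma^2\ge\int_{d\le2}(nF''^2-C\lambda^2d^2)\sigma^2 .
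\]
Therefore
\[
-4(\beta\sigma,Pw)\ge\int\beta(|\nabla_x\sigma|^2-7F'^2\sigma^2)+\int_{d\le2}(3nF''^2-C\lambda-C\lambda^2d^2)\sigma^2.
\]
The rest of the last term in \eqref{eq_identity} is at least
\[
-\tfrac23\|Pw\|^2-\tfrac23\|Qv\|^2-4\|H\|^2-7\int F''^2\sigma^2-6\int_{d\ge1}F''^2\sigma^2 .
\]
As $3n\ge9$, the total coefficient of $\sigma^2$, including that in \eqref{eq_R}, is at least
\[
F''F'^2+2F''^2-C\lambda\jd^{-2}-C\lambda^2d^2\jd^{-4}.
\]
Since $F''F'^2\ge c\lambda^3d^2\jd^{-4}$, this exceeds $\jd^{-2}$ for large $\lambda$. We conclude that
\begin{equation}\label{eq_Z}
\begin{aligned}
\mathcal Z&:=\|Pw\|^2+\|Qv\|^2+\int\Hess\psi(Y,Y)+\beta|\nabla_x\sigma|^2+\jd^{-2}\sigma^2\\
&\le C\|H\|^2+C\lambda T^{-1/4}E .
\end{aligned}
\end{equation}
It remains to bound $E$ by $\mathcal Z$.

\emph{Step 4: a Hardy inequality near the diagonal.} Let $\xi=\nabla\varphi(y)$ and $\Xi=(\pi\xi,\xi)$. Then $\Xi(d^2)=0$. For $d\le2$, \eqref{eq_phi2} gives
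\[
\dv\Xi=\rho_y^{-2}\big(\Delta_{g_0}\varphi+(n-2)|d\varphi|_{g_0}^2\big)+\cO(\ell_y^{-3})\ge|\xi|^2+\tfrac12\rho_y^{-2}.
\]
We have $\int\chi v^2\dv\Xi=-2\int\chi v\,\Xi v$ and $\Xi v=\pi\xi\cdot(\nabla_x\sigma-Y_x+\pi Y_y)$. Hence
\[
\tfrac12\int\chi\rho_y^{-2}v^2\le\int\chi|\nabla_x\sigma-Y_x+\pi Y_y|^2\le C\mathcal Z .
\]
Since $w=\sigma-v$, it follows that
\begin{equation}\label{eq_Hardy}
\int_{d\le1}\gamma_xw^2+\gamma_yv^2\le C\mathcal Z.
\end{equation}

\emph{Step 5: away from the diagonal.} In this step $\nabla=\nabla_y$ and $\gamma=\gamma_y$, so that $\gamma\le1$ and $|\nabla\gamma|\le C\gamma$. Let
\[
\mathcal I=\int\gamma(|\nabla v|^2+\lambda^2v^2),\qquad\mathcal E=\lambda^{-1}(\mathcal I+\|Qv\|^2).
\]
We pair $Qv$ with $\theta v$, where $\theta=\gamma$ or $\theta=\gamma|\nabla\psi_1|^2$, and with $\lambda^{-1}\gamma\nabla\psi_1\cdot\nabla v$. Integrating by parts in $y$, we obtain
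\[
\Big|\int\theta\big(|\nabla v|^2-\lambda^2|\nabla\psi_1|^2v^2\big)\Big|+\int\gamma(\nabla\psi_1\cdot\nabla v)^2\le C\mathcal E .
\]
With the second choice of $\theta$, this and Lemma \ref{lem_dist} (i) give
\[
\lambda^2\int\gamma|\nabla\psi_1|^4v^2\le\int\gamma|\nabla\psi_1\wedge\nabla v|^2+C\mathcal E\le C\mathcal Z+C\mathcal E.
\]
Now $|\nabla\psi_1|\ge1/2$ for $d\ge1$. Using \eqref{eq_Hardy} and then the first choice of $\theta$, we get $\mathcal I\le C\lambda^2\mathcal Z+C\mathcal E$. Thus $\mathcal I\le C\lambda^2\mathcal Z$ for large $\lambda$. The same argument in the variable $x$ applies to $w$, and so $E\le C\lambda^2\mathcal Z$.

We now fix $\lambda$. For large $T$, \eqref{eq_Z} gives $E+\|Qv\|^2\le C\|H\|^2$. As $\gamma_y\ge\rho_y^{-2}/2$, this bounds the terms with $v$ and $\nabla_yv$. The term with $\nabla_y^2v$ is bounded by the interior elliptic estimate for $Q$ on balls of radius one.
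\end{proof}

\subsection{The estimate for functionals}
We return to the original coordinates. Let $\cH=\{u\in L^2(D):\Delta_gu=0\}$. For $y\in\Omega$ we give $\cH$ the Hilbert norm
\[
\|u\|_y^2=\int_De^{-2\psi(x,y)}u(x)^2\varrho(x)^2\,dV_g(x).
\]
For a bounded linear map $A:\cH\to\R^k$, let $\|A\|_{*,y}$ be the corresponding Hilbert--Schmidt norm.

\begin{thm}\label{thm_Carleman}
Let $T$ be large, and let $A\in H^2(\Omega;\cH^*\otimes\R^k)$ have compact support. Then, with $C$ independent of $\kappa$, $T$ and $k$,
\[
\sum_{j=0}^2\int_\Omega\rho^{-2j}\|\p^jA(y)\|_{*,y}^2\,dy\le C\int_\Omega\rho^{-2}\|\Delta_gA(y)\|_{*,y}^2\,dy .
\]
\end{thm}

\begin{proof}
We may assume that $k=1$ and that $A$ is smooth. For each $y$, the map $u\mapsto e^{-\psi}\varrho^{1-n/2}u$ is an isometry of $(\cH,\|\cdot\|_y)$ onto the kernel of $P$ in $L^2(D,\widehat g)$. By the Riesz theorem there is $v\in C_0^\infty(\Omega;L^2(D))$ with $Pv=0$ and
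\[
\varrho(y)^{1-n/2}A(y)u=\int_Dv\,e^{-\psi}\varrho^{1-n/2}u\,dV_{\widehat g}(x),\qquad u\in\cH .
\]
Differentiate in $y$, and recall that $\nabla\psi$ and $\nabla^2\psi$ are bounded. This shows that the left hand side in the theorem is at most $C$ times that in Proposition \ref{prop_two}.

By \eqref{eq_conf}, $Q^*v$ represents $\varrho^{-1-n/2}\Delta_gA$ in the same way. So the squared norm of the orthogonal projection of $Q^*v$ onto $\operatorname{Ker}P\subset L^2(D\times\Omega)$ is at most $C\int\rho^{-2}\|\Delta_gA\|_{*,y}^2\,dy$. Since $(\operatorname{Ker}P)^\perp$ is the closure of $P^*C_0^\infty(D\times\Omega)$, this squared norm equals $\inf_w\|P^*w+Q^*v\|^2$.
\end{proof}

We also need some elementary properties of the norms. Let $\rho_*=\sup_D\rho$.

\begin{lem}\label{lem_norms}
Let $u\in\cH$ and $y,y'\in\Omega$.
\begin{itemize}
\item[(i)] $|\p^2u(y)|\le C\rho(y)^{1+n/2}\|u\|_y$.
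\item[(ii)] If $|u(x)|\le|x-y|^2$ on $D$, then $\|u\|_y\le C\rho(y)^{-1-n/2}$.
\item[(iii)] $\|u\|_{y'}\le e^{C\rho_*|y-y'|}\|u\|_y$ and $\|u\|_{L^2(D)}\le e^{C\rho_*}\|u\|_y$.
\item[(iv)] If $|y|>t>b$, then $\|u\|_{L^2(D\setminus B_t)}\le C(t,T)\|u\|_y$.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) is the interior estimate on the ball $|x-y|<1/\rho(y)$, where $\psi\le C$. In (ii), the region $d\le\ell_y$ contributes at most
\[
C\rho_y^2\int e^{-c\rho_y|x-y|}|x-y|^4\,dx\le C\rho_y^{-n-2}
\]
to $\|u\|_y^2$. Elsewhere $\psi\ge c(\ell_x+\ell_y)$, which gives the same bound. Part (iii) follows from $d(y,y')\le C\rho_*|y-y'|$ and $\psi\le C\rho_*$. Finally, $\varphi\le(1-b^2/t^2)^{-1}$ on the ball $|z|\le1/t$ by \eqref{eq_phi}, which gives (iv).
\end{proof}

\section{Proof of Theorem \ref{thm_local}}\label{sec_local}

Let $(g,G)$ be $\delta$--flat. Affine functions are harmonic, and $\Delta_g$ is a positive multiple of $a:\p^2=a^{ij}\p_i\p_j$. Matrices carry the Hilbert--Schmidt norm. All constants below are uniform for small $\delta$, which is chosen last.

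\subsection{A Laurent expansion}
Consider the known compact operator $L^2(S,dV_g)\to L^2(B_1,dV_g)$, $f\mapsto Gf|_{B_1}$. Let $s_1\ge s_2\ge\dots$ be its nonzero singular values, with orthonormal singular vectors $f_j\in L^2(S)$ and $f_{-j}\in L^2(B_1)$. Put $s_{-j}=s_j$ and
\[
u_j=Gf_j,\qquad j\in\mathbb Z\setminus\{0\}.
\]
These functions are known on $B_r$ and bounded in $L^2(B_{10})$. For $j>0$ we have $u_j=s_jf_{-j}$ on $B_1$ and $u_{-j}=s_jf_j$ on $S$.

By the Caccioppoli inequality and Weyl's law, the restriction of harmonic functions from $B_{t+1/k}$ to $B_t$, $1\le t\le2$, has $i$th singular value at most $Cki^{-1/n}$. Our operator factors through $k$ such maps, so $s_{ki}\le C(Cki^{-1/n})^k$. Taking $i$ to be a large multiple of $k^n$, we get
\begin{equation}\label{eq_sing}
s_j\le C\exp(-c|j|^{1/(n+1)}).
\end{equation}

For $u,v$ harmonic in a concentric annulus, the flux
\[
W(u,v)=\int_{|x|=t}(v\,\p_\nu u-u\,\p_\nu v)\,dS_g
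\]
is independent of $t$. We set $c_j(u)=\operatorname{sgn}(j)s_j^{-1}W(u,u_{-j})$. Green's formula and the symmetry of $G$ give $c_j(u_i)=\delta_{ij}$.

\begin{lem}\label{lem_Laurent}
There are radii $1<r_1<r<b<r_2<r_3<r_4<3/2$, depending only on $n$, and numbers $\omega_j,\omega_j'$, given by fixed multiples of fixed powers of $s_j$ for each sign of $j$, such that the following holds. Let
\[
\Omega=\{r_1<|x|<r_4\},\qquad\Omega'=\{r_3<|x|<r_4\}.
\]
The $C^m$ norms of $u_j$ on fixed neighborhoods of $\overline\Omega$ and $\overline{\Omega'}$ are at most $\omega_j$ and $\omega_j'$, respectively. For $u\in\cH$,
\begin{equation}\label{eq_coef}
\omega_j|c_j(u)|\le Cs_j^c\|u\|_{L^2(D)},\qquad\omega_j'|c_j(u)|\le Cs_j^c\|u\|_{L^2(D\setminus B_{r_2})},
\end{equation}
and $u=\sum c_j(u)u_j$ on a fixed neighborhood of $\overline\Omega$.
\end{lem}

\begin{proof}
We use two standard inequalities, valid for $1<t<2$ and for $u$ harmonic in $B_3$ and in $B_{10}\setminus\overline B_1$, respectively:
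\begin{align*}
\|u\|_{C^m(\overline B_t)}&\le C_t\|u\|_{L^2(B_1)}^{1-\theta(t)}\|u\|_{L^2(B_3)}^{\theta(t)},\\
\|u\|_{C^m(\overline B_2\setminus B_t)}&\le C_t\|u\|_{L^2(S)}^{\alpha(t)}\|u\|_{L^2(B_{10}\setminus B_1)}^{1-\alpha(t)}.
\end{align*}
Here $\alpha(t),\theta(t)\in(0,1)$, and $\theta(t)\to0$ as $t\to1$. The first is the three balls inequality given by the almost monotonicity of the frequency function \cite{GL}. The second is the propagation of smallness \cite{ARRV}. For $j>0$ they bound $u_j$ by $Cs_j^{1-\theta(t)}$ and $u_{-j}$ by $Cs_j^{\alpha(t)}$ on the respective sets.

Proceeding from right to left, choose
\[
1<t_3'<t_3<r_1<r<b<r_2<t_2'<t_2<r_3<r_4<t_1'<t_1=3/2
\]
so that $\theta(t_i')<\alpha(t_i)$. For $j>0$ let
\[
\omega_j=\omega_j'=Cs_j^{1-\theta(t_1')},\qquad\omega_{-j}'=Cs_j^{\alpha(t_2)},\qquad\omega_{-j}=Cs_j^{\alpha(t_3)}.
\]
To obtain \eqref{eq_coef}, compute $c_j(u)$ on a sphere with radius in $(t_1,2)$. Compute $c_{-j}(u)$ on a sphere with radius in $(1,t_3')$ for the first inequality, and in $(r_2,t_2')$ for the second.

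By \eqref{eq_sing} the series converges in $C^m$ near $\overline\Omega$, and $u'=u-\sum c_j(u)u_j$ satisfies $W(u',u_j)=0$ for all $j$. If $f\in L^2(S)$ or $f\in L^2(B_1)$ is orthogonal to the singular vectors, then $Gf=0$ on $D$ by unique continuation. Hence the layer potential $x\mapsto W(u',G(\cdot,x))$, taken over any sphere in the annulus of convergence, vanishes on $B_1\cup S$. It then vanishes on both sides of the sphere, and its jump $u'$ is zero.
\end{proof}

From now on we use Section \ref{sec_Carleman} with these $\Omega$ and $b$.

\subsection{The semidefinite program}
Fix $\kappa\ge1$. Note that $\rho$ is an explicit function, independent of $g$. Suppose that we know a measurable symmetric matrix function $\widetilde a$ with
\begin{equation}\label{eq_hyp}
|\widetilde a-a|\le\rho^{-n/2}\quad\text{on}\quad\Omega .
\end{equation}
Set $\tau=\rho_*^2$, $\eta=\tau^{-n}$ and $J=\lceil\tau^{n+1}\rceil$. By \eqref{eq_sing} and \eqref{eq_coef},
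\begin{equation}\label{eq_tail}
\sum_j\omega_j\|c_j\|_{\cH^*}\le C,\qquad\sum_{|j|>J}\omega_j\|c_j\|_{\cH^*}\le Ce^{-c\tau},
\end{equation}
where $\cH$ carries the norm of $L^2(D)$.

By splines we mean tensor product splines of degree $m$ on the grid $\eta\mathbb Z^n$. They belong to $H^m(\Omega)$. Let $\Pi$ be a local quasi-interpolation operator with values in the splines \cite{LS}. Thus $\Pi u(y)$ depends linearly on the restriction of $u$ to $B(y,C\eta)$, and
\begin{equation}\label{eq_spline}
|\p^i(\Pi u-u)(y)|\le C\eta^{k-i}\sup_{B(y,C\eta)}|\p^ku|,\qquad0\le i\le k\le m.
\end{equation}
Let
\[
\Omega_0=\Big\{r_1<|y|<\frac{r_1+r}2\Big\},\qquad\Omega_1=\Big\{\frac{r_1+r}2\le|y|\le\frac{r_3+r_4}2\Big\}.
\]
Cover $\Omega_1$ by those cubes $I$ of the grid $\tau^{-1}\mathbb Z^n$ which meet it, and denote their centers by $y_I$. Finally, put
\[
M_I(k)^2=\tau^n\int_\Omega e^{-\tau|y-y_I|}|\p^2k(y)|^2\,dy .
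\]

We look for a unit vector $\be$ in some Euclidean space, and splines $K_j$, $0<|j|\le J$, with values in that space. Writing $K_\zeta=\sum\zeta_jK_j$ and $|\zeta|_\omega^2=\sum\omega_j^2\zeta_j^2$ for $\zeta\in\R^{2J}$, and $c(u)=(c_j(u))_{0<|j|\le J}$, we require:
\begin{itemize}
\item[(a)] $\|K_j\|_{H^m(\Omega)}\le C_0\omega_j$ and $\|K_j\|_{H^m(\Omega')}\le C_0\omega_j'$;
\item[(b)] $\|K_j-\be\,\Pi u_j\|_{L^2(\Omega_0)}=0$;
\item[(c)] $\|K_{c(l)}-\be\,l\|_{L^2(\Omega)}\le C_0e^{-\tau/C_0}$ for $l=1,x_1,\dots,x_n$;
\item[(d)] for every cube $I$ and all $\zeta\in\R^{2J}$,
\[
\tau^n\int_I|\widetilde a:\p^2K_\zeta|^2\,dy\le C_0\rho(y_I)^{-n}M_I(K_\zeta)^2+C_0e^{-\tau/C_0}|\zeta|_\omega^2 .
\]
\end{itemize}
Only known quantities enter these conditions. After squaring (a)--(c), they depend affinely on the Gram matrix $\mathcal Q$ of the vector $\be$ and the spline coefficients of the $K_j$. For each $I$, condition (d) says that a matrix of order $2J$ is positive semidefinite. Every positive semidefinite matrix is a Gram matrix. Hence (a)--(d), with $|\be|^2=1$, form a semidefinite program of size $\rho_*^C$. The scalar functions
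\[
k_j=\langle K_j,\be\rangle
\]
are read off from one row of $\mathcal Q$.

\begin{lem}\label{lem_feasible}
There is $C_0$, depending only on $n$, such that for large $T$ the functions $K_j^0=\be\,\Pi u_j$ satisfy \textup{(a)--(d)}, for any unit vector $\be$.
\end{lem}

\begin{proof}
Conditions (a)--(c) follow from Lemma \ref{lem_Laurent}, \eqref{eq_tail} and \eqref{eq_spline}, since $\Pi l=l$. Let $u_\zeta=\sum\zeta_ju_j$. If $B(y,2/\tau)\subset\Omega$, we apply the interior estimate to $u_\zeta$ minus an affine function, and then the Poincar\'e inequality. By \eqref{eq_spline} this gives
\[
|\p^2(\Pi u_\zeta-u_\zeta)(y)|^2\le C(\eta\tau)^2\tau^n\int_{B(y,2/\tau)}|\p^2u_\zeta|^2 .
\]
At the other points of $\Omega$, the left hand side is at most $CJ|\zeta|_\omega^2$, and $|y-y_I|\ge c$. Since $\eta\tau\le\rho_*^{-n}$, we get
\begin{equation}\label{eq_M}
M_I(\Pi u_\zeta-u_\zeta)\le C\rho_*^{-n}M_I(u_\zeta)+Ce^{-c\tau}|\zeta|_\omega .
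\end{equation}
In particular $M_I(u_\zeta)\le2M_I(\Pi u_\zeta)+Ce^{-c\tau}|\zeta|_\omega$. Now (d) follows from \eqref{eq_hyp} and the identity
\[
\widetilde a:\p^2\Pi u_\zeta=(\widetilde a-a):\p^2u_\zeta+\widetilde a:\p^2(\Pi u_\zeta-u_\zeta).\qedhere
\]
\end{proof}

\subsection{Accuracy of the solutions}

\begin{prop}\label{prop_accuracy}
One can fix $T$ and $C_1$, depending only on $n$, so that for all $\kappa\ge1$ and all $\widetilde a$ satisfying \eqref{eq_hyp}, every solution of \textup{(a)--(d)} satisfies
\[
\sum_{j=1}^\infty|\p^2(k_j-u_j)(y)|^2\le C_1\rho(y)^{-n-1},\qquad y\in\Omega .
\]
Here $k_j=0$ for $j>J$.
\end{prop}

\begin{proof}
Constants which may depend on $T$ are denoted by $C_T$. For $u\in\cH$ set
\[
A(y)u=K_{c(u)}(y)-K^0_{c(u)}(y),\qquad A_0(y)u=u_{c(u)}(y).
\]
By (b), $A=0$ on $\Omega_0$. By (a), the second inequality in \eqref{eq_coef}, and Lemma \ref{lem_norms} (iv),
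\begin{equation}\label{eq_cutoff}
\sum_{j=0}^2\int_{\Omega'}\|\p^jA(y)\|_{*,y}^2\,dy\le C_T .
\end{equation}
Since $e^{C\rho_*-c\tau}\le C$, Lemma \ref{lem_norms} (i), (iii) and \eqref{eq_tail} give
\begin{equation}\label{eq_A0}
\|\p^2A_0(y)\|_{*,y}\le C\rho(y)^{1+n/2}.
\end{equation}

Both $K$ and $K^0$ satisfy (d). Using also \eqref{eq_hyp} and \eqref{eq_M}, we obtain
\[
\tau^n\int_I|\Delta_g(Au)|^2\,dy\le C\rho(y_I)^{-n}\big(M_I(Au)^2+M_I(A_0u)^2\big)+Ce^{-c\tau}|c(u)|_\omega^2 .
\]
We sum this over an orthonormal basis of $(\cH,\|\cdot\|_{y_I})$. The last term contributes at most $Ce^{C\rho_*-c\tau}\le C$. In the other terms we may replace $\|\cdot\|_{*,y_I}$ and $\rho(y_I)$ by $\|\cdot\|_{*,y}$ and $\rho(y)$, at the cost of a factor $e^{C\rho_*|y-y_I|}\le e^{\tau|y-y_I|/2}$. Multiplying by $\tau^{-n}\rho(y_I)^{-2}$, summing over $I$, and using \eqref{eq_A0}, we get
\[
\int_{\Omega_1}\rho^{-2}\|\Delta_gA\|_{*,y}^2\,dy\le C\int_\Omega\rho^{-n-2}\|\p^2A\|_{*,y}^2\,dy+C .
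\]
Multiply $A$ by a cutoff equal to $1$ for $|y|\le r_3$ and to $0$ for $|y|\ge(r_3+r_4)/2$, and apply Theorem \ref{thm_Carleman}. With \eqref{eq_cutoff}, this gives
\[
\sum_{j=0}^2\int_\Omega\rho^{-2j}\|\p^jA\|_{*,y}^2\,dy\le C\int_\Omega\rho^{-n-2}\|\p^2A\|_{*,y}^2\,dy+C_T .
\]
All terms are finite and $\rho^{-n-2}\le T^{-1}\rho^{-4}$. We fix $T$ so large that the integral on the right is absorbed. Then
\begin{equation}\label{eq_bound}
\int_\Omega\|A(y)\|_{*,y}^2\,dy\le C_T .
\end{equation}

Let $u$ be harmonic in $B_3$. For each $y\in\Omega$, split $u$ into its first order Taylor polynomial at $y$ and a remainder. Both belong to $\cH$. The polynomial is a combination of $l=1,x_1,\dots,x_n$ with coefficients $\cO(\|u\|_{L^2(B_3)})$, and $\|Al\|_{L^2(\Omega)}\le2C_0e^{-\tau/C_0}$ by (c). To the remainder we apply Lemma \ref{lem_norms} (ii) and \eqref{eq_bound}. Thus
\[
\|\rho^{1+n/2}Au\|_{L^2(\Omega)}+\|Au\|_{H^m(\Omega)}\le C_T\|u\|_{L^2(B_3)},
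\]
where the $H^m$ bound comes from (a) and \eqref{eq_tail}. Let $t=\rho(y)^{-1/(n+4)}$. By \eqref{eq_phi2}, $\rho$ is comparable to $\rho(y)$ on $\Omega\cap B(y,t)$. The Sobolev inequality on this set gives
\begin{align*}
|\p^2(Au)(y)|&\le C_T\big(t^{-2-n/2}\rho(y)^{-1-n/2}+t^{m-2-n/2}\big)\|u\|_{L^2(B_3)}\\
&\le C_T\rho(y)^{-(n+1)/2}\|u\|_{L^2(B_3)} .
\end{align*}

For $1\le j\le J$ we have $k_j-u_j=\langle Au_j,\be\rangle+(\Pi u_j-u_j)$. The second derivatives of the last term are $\cO(\eta)\|u_j\|_{L^2(B_3)}$. Also $\sum_{j>0}\|u_j\|_{L^2(B_3)}^2\le C$, because $G$ is bounded on $B_3\times S$. The terms with $j>J$ contribute $\cO(e^{-c\tau})$ by \eqref{eq_sing}. The proposition follows.
\end{proof}

\subsection{The iteration}
For a symmetric trace free matrix $h$ and $y\in\Omega$, we have
\begin{equation}\label{eq_span}
\sum_{j>0}|h:\p^2u_j(y)|^2=\|h:\p_y^2G(y,\cdot)\|_{L^2(S)}^2\ge c|h|^2 .
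\end{equation}
For $G_e$ the inequality holds because $h:\p^2|x|^{2-n}=n(n-2)h(x,x)|x|^{-n-2}$. It persists for small $\delta$, since interior estimates give $\|Gf-G_ef\|_{C^2(B_2)}\le C\delta\|f\|_{L^2(S)}$.

Let $T_1$ be a large constant. Where $\rho(y)>T_1$, Proposition \ref{prop_accuracy} shows that the lower bound \eqref{eq_span} also holds for the $k_j$, with $c/2$ in place of $c$. At such points, let $a'(y)$ be the unique symmetric matrix of trace $n$ which minimizes
\[
\sum_{j=1}^J|a':\p^2k_j(y)|^2 .
\]
The matrix $a(y)$ is a competitor, and $a:\p^2k_j=a:\p^2(k_j-u_j)$. Hence
\begin{equation}\label{eq_gain}
|a'-a|\le C_2\rho^{-(n+1)/2}\quad\text{where}\quad\rho>T_1,
\end{equation}
with $C_2$ independent of $T_1$. Elsewhere in $\Omega$ we set $a'=I$.

Write $\varphi_N,\rho_N$ for the functions with $\kappa=\kappa_N$. Let $a_1=I$, and let $a_{N+1}$ be the function $a'$ obtained from $\kappa=\kappa_N$ and $\widetilde a=a_N$. We claim that
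\begin{equation}\label{eq_induction}
|a_N-a|\le\rho_N^{-n/2}\quad\text{on}\quad\Omega .
\end{equation}
From \eqref{eq_phi} we get $\varphi_{N+1}\le(1+\frac1{2n})\varphi_N$, so that $\rho_{N+1}^{-n/2}\ge\rho_N^{-n/2-1/4}$. Fix $T_1\ge C_2^4$. Then choose $\delta$ so small that $|a-I|\le\min(\rho_1^{-n/2},T_1^{-n})$ on $\Omega$. This gives \eqref{eq_induction} for $N=1$. If it holds for $N$, the program is solvable by Lemma \ref{lem_feasible}. The estimate for $N+1$ follows from \eqref{eq_gain} where $\rho_N>T_1$, and from the choice of $\delta$ elsewhere.

Fix $r'\in(r,b)$. By \eqref{eq_phi}, $\varphi_N\ge\kappa_N(b^2/r'^2-1)$ on $\Omega\cap B_{r'}$, while $\varphi_N\le C\kappa_N$ on $D$. This gives the stated accuracy and size.

Finally, $\sqrt{\det g}\,g^{-1}=\mu a$ for a positive function $\mu$, which is known on $B_r$. The coordinates are harmonic, so $\p_i(\mu a^{ij})=0$, that is,
\[
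\p_k\log\mu=-(a^{-1})_{kj}\,\p_ia^{ij}.
\]
Integration along rays gives $\mu$ on $B_{r'}$, and $g=(\det\mu a)^{1/(n-2)}(\mu a)^{-1}$. Theorem \ref{thm_local} is proved.

\section{Proof of Theorem \ref{thm_global}}\label{sec_global}

\subsection{Reconstruction at the boundary}
We begin with a standard reduction to interior data, see \cite{LU} and \cite[Section 2]{OAI}. The full symbol of $\Lambda_g^\Gamma$ is found by testing on oscillating functions. By \cite{LeeU}, it gives the Taylor series of $g$ on $\Gamma$ in boundary normal coordinates $(x',x_n)$, through an explicit recursion. We attach to $M$ a cap
\[
U=\{-\vartheta(x')<x_n<0\},
\]
where $0\le\vartheta\in C_0^\infty(\Gamma)$ is small and $\{\vartheta>0\}$ is nonempty and connected. Using Borel's lemma, we give $U$ a metric with this Taylor series. The result is a smooth compact connected manifold $(\widetilde M,g)$ in which $U$ is known. Let $X$ be its interior and $G$ its Dirichlet Green function.

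For $f\in C_0^\infty(U)$, the function $Gf$ minimizes $\frac12\int|du|^2-\int fu$ over $H_0^1(\widetilde M)$. Minimizing first over the part in $M$, we see that $Gf|_U$ is the limit of any minimizing sequence of the known quadratic functional
\[
\frac12\int_U|du|^2\,dV_g+\frac12\langle\Lambda_g^\Gamma u,u\rangle-\int_Ufu\,dV_g .
\]
Here $u$ ranges over the smooth functions on $\overline U$ which vanish near $\p\widetilde M$. Thus Galerkin's method gives $G$ on $U\times U$.

\subsection{Known sets}
Fix open balls $U_0\Subset U_1\Subset U$, and define
\[
\iota(x)=G(x,\cdot)|_{U_0},\qquad x\in X .
\]
If $\iota(x)=\iota(x')$, then $G(x,\cdot)=G(x',\cdot)$ away from $x,x'$ by unique continuation, and comparing the singularities gives $x=x'$. The same argument shows that $d\iota$ is injective outside $\overline U_0$. We call a connected open set $\mathcal W$, with $U\subset\mathcal W\subset X$, \emph{known} if we have constructed the set $\iota(\mathcal W)$ with its charts and the metric $\iota_*g$.

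\begin{lem}\label{lem_cont}
Let $\mathcal W$ be a given connected Riemannian manifold, and let $-\Delta_gu=f$ on $\mathcal W$. Then $u$ can be computed from $f$ and the restriction of $u$ to a nonempty open set $V$. In particular, if $\mathcal W\subset X$ is known, then $G$ can be computed on $\mathcal W\times\mathcal W$.
\end{lem}

\begin{proof}
Let $\phi\in C_0^\infty(\mathcal W')$, where $\mathcal W'\Subset\mathcal W$ is open, connected and meets $V$. By unique continuation, the functions $-\Delta_gw+\phi'$, with $w\in C_0^\infty(\mathcal W')$ and $\phi'\in C_0^\infty(V\cap\mathcal W')$, are dense in $L^2(\mathcal W')$. Projections onto finite dimensional subspaces therefore give $-\Delta_gw_k+\phi_k'\to\phi$, and
\[
\int u\phi\,dV_g=\lim_{k\to\infty}\int(fw_k+u\phi_k')\,dV_g.
\]
For the last assertion, first continue $Gf$ from $U$ to $\mathcal W$ for $f\in C_0^\infty(U)$. By symmetry this gives $Gf|_U$ for $f\in C_0^\infty(\mathcal W)$, which we continue again.
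\end{proof}

\subsection{Continuation}
The function $u_0=G1_{U_0}$ is positive on $X$, vanishes on $\p\widetilde M$, and is the integral of $\iota(x)$ over $U_0$. For small $\varepsilon>0$, the set $X_\varepsilon=\{u_0>\varepsilon\}$ contains $\overline U_1$ and is relatively compact in $X$. By the maximum principle it is connected. These sets exhaust $X$. We fix $\varepsilon$, and let $h>0$ be a small parameter.

For $p\in\overline X_\varepsilon\setminus U_1$ choose an orthonormal coframe at $p$. Let $f^i\in L^2(U_0)$ be the functions of least norm for which $d(Gf^i)(p)$, $1\le i\le n$, form this coframe. They exist because $d\iota$ is injective, and are bounded uniformly in $p$. Set
\begin{equation}\label{eq_chart}
x_i=h^{-1}\big(Gf^i-Gf^i(p)\big).
\end{equation}
By compactness, the following holds for all such $p$ when $h$ is small enough. The functions \eqref{eq_chart} map a neighborhood of $p$ diffeomorphically onto $B_{10}$, and in this chart $(h^{-2}g,h^{n-2}G)$ is $\delta$--flat. Moreover, the ratio of the distance of $h^{-2}g$ to the Euclidean distance tends to $1$ uniformly as $h\to0$.

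Let $\nu=(r'-r)/4$. Let $\mathcal C_k$ be the set of points joined to $U_1$ by a path in $X_\varepsilon$ of length at most $k\nu h$, and put
\[
\mathcal W_k=U\cup\{x\in X:\operatorname{dist}(x,\mathcal C_k)<(r+\nu)h\}.
\]
We show by induction that $\mathcal W_k$ is known. For small $h$, the $2h$--neighborhood of $U_1$ lies in $U$, so $\mathcal W_0=U$.

Suppose that $\mathcal W_k$ is known. Then so are $\mathcal C_k$ and, by Lemma \ref{lem_cont}, $G$ on $\mathcal W_k\times\mathcal W_k$. Let $p\in\mathcal C_k\setminus U_1$. We can compute the functions \eqref{eq_chart} on $\mathcal W_k$. The set $\mathcal C_k$ is path connected and contains $U_1$, so it contains a path from $p$ which leaves the chart. Let $p'$ be the first point on this path with $|x|=5$, and rotate the coordinates so that $p'$ is the center of $S$. Then $B_r\cup S\subset\mathcal W_k$.

Theorem \ref{thm_local} now gives the metric on $B_{r'}$, which contains the geodesic ball of radius $(r+3\nu)h$ about $p$. Lemma \ref{lem_cont}, applied in $B_{r'}$, gives $\iota$ on this ball. Since $\iota$ is injective, this tells us which of its points coincide with points constructed from other charts. We do this for all $p$ in a finite $\nu h$--net of $\mathcal C_k\setminus U_1$. The resulting balls and $U$ cover the $(r+2\nu)h$--neighborhood of $\mathcal C_k$. Hence they cover $\mathcal W_{k+1}$, which is therefore known.

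Every compact subset of $X_\varepsilon$ lies in some $\mathcal C_k$. So for all sufficiently small $h$ the procedure returns the same Riemannian manifold $\iota(X_\varepsilon)$. Letting $\varepsilon\to0$, we obtain $\iota(X)$. Removing the cap and its base, and taking the metric completion, gives $(M,g)$.

It remains to locate all of $\Gamma$ in the boundary of this copy of $M$. For $f\in C_0^\infty(\Gamma)$, the Cauchy data of $u_f$ on the base of the cap are known. Extend $u_f$ smoothly across the base with the Taylor series determined by these data and the equation. This can be done on a known open set, on which the extension and its Laplacian are known. Lemma \ref{lem_cont} then gives $u_f$ in the reconstructed interior. The boundary values $u_f|_{\p M}=f$, $f\in C_0^\infty(\Gamma)$, identify the points of $\Gamma$. The proof of Theorem \ref{thm_global} is complete.

\appendix

\section{Estimates for the distance function}\label{app}

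We prove Lemma \ref{lem_dist}. All geometric notions refer to $\widehat g$. Let $\mathsf c:[0,d]\to\{|z|\le1\}$ be the unit speed geodesic from $y$ to $x$, and write $\rho(t)$, $\ell(t)$ for the values along it. For a function or vector field $V$ along $\mathsf c$, the Sobolev inequality on an interval of length comparable to $\min(d,\ell(t))$ gives
\begin{equation}\label{eq_trace}
\min(d,\ell(t))\,\rho(t)^{-2}|V(t)|^2\le C\int_0^d|V'|^2+\tfrac12\rho^{-2}|V|^2 .
\end{equation}

\emph{Proof of} (i). We have $\Hess\psi(Y,Y)=F''(Y\cdot\nabla d)^2+F'\Hess d(Y,Y)$, and $Y\cdot\nabla d$ is the component of $Y_x-\pi Y_y$ along $\dot{\mathsf c}$. Let $V$ be the normal Jacobi field whose end values are the normal parts of $Y_y$ and $Y_x$. The second variation formula and \eqref{eq_curv} give
\[
\Hess d(Y,Y)\ge\int_0^d|V'|^2+\tfrac12\rho^{-2}|V|^2 .
\]
The right hand side is at least $d^{-1}|(Y_x-\pi Y_y)^\perp|^2$, and $F'/d\ge F''$. This proves the first inequality. The second follows from \eqref{eq_trace} at $t=0$ and $t=d$, because $\arctan(d)\min(\jd,\ell)\le C\min(d,\ell)$.

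\emph{Proof of} (ii). Write $\Delta_x(d^2/2)=n+E_x$ and $\Delta_y(d^2/2)=n+E_y$. Then
\[
\Delta_x\psi=f(d)+\frac{F'}dE_x,\qquad\Box\psi=\frac{F'}d(E_x-E_y).
\]
The functions $E_x,E_y$ vanish to second order on the diagonal, and are exchanged when $x$ and $y$ are exchanged. Their difference therefore vanishes to third order. Rescaling by $\ell_y$, we get for $d\le\ell_y$ and $j\le2$
\[
|\nabla^jE_x|\le Cd^{2-j}\ell_y^{-2},\qquad|\nabla^j(E_x-E_y)|\le Cd^{3-j}\ell_y^{-3},
\]
and $|\nabla^2d^2|\le C$. Also $|\nabla^j(F'/d)|+|\nabla^jf(d)|\le C\lambda\jd^{-1-j}$. This proves (ii), and the bound on $\nabla\psi_1$ and $\nabla^2\psi_1$ for $d\le\ell_y$.

\emph{Proof of} (iii). Let $d\ge\ell_y$, so that $\ell(t)\le2d$ for all $t$. Put $\epsilon=1/100$. For normal fields along $\mathsf c$ we use the norms
\[
\|V\|_1=\sup\rho^{3\epsilon}\big(\ell^{-1}|V|+|V'|\big),\qquad\|Z\|_0=\sup\ell\rho^{6\epsilon}|Z| .
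\]
We first claim that the solution of
\[
V''+R(V,\dot{\mathsf c})\dot{\mathsf c}=Z,\qquad V(0)=V(d)=0,
\]
satisfies $\|V\|_1\le C\|Z\|_0$. By \eqref{eq_curv}, $|V|''\ge\frac12\rho^{-2}|V|-|Z|$. Hence $|V(t)|\le\int k(t,s)|Z(s)|\,ds$, where $k$ is the Dirichlet Green function of $-\p_t^2+\frac12\rho^{-2}$. The maximum principle gives $k(t,s)\le\min(k(t,t),k(s,s))$. By \eqref{eq_trace} applied to $k(t,\cdot)$, we have $k(t,t)\le C\rho(t)^{1+\epsilon}$. Therefore
\[
k(t,s)\le C\rho(t)^{1-4\epsilon}\rho(s)^{5\epsilon},
\]
and \eqref{eq_length} gives $|V|\le C\ell\rho^{-3\epsilon}\|Z\|_0$. As $|R|\le C\ell^{-2}$, the equation bounds $V''$, and interpolation on intervals of length comparable to $\ell$ bounds $V'$. This proves the claim.

Now move the endpoints to $\exp_x(\rho_x^{1-7\epsilon}\xi)$ and $\exp_y(\rho_y^{1-7\epsilon}\xi')$, with $\xi,\xi'$ small. We do so by a diffeomorphism $\Psi$ which, in normal coordinates at $x$ and $y$, is a translation cut off to the balls of radius $\ell_x/10$ and $\ell_y/10$. These balls are disjoint. In Fermi coordinates along $\mathsf c$, a graph $V(t)$ is a geodesic of $\Psi^*\widehat g$ from $y$ to $x$ when
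\[
V''+R(V,\dot{\mathsf c})\dot{\mathsf c}=\mathcal N(t,V,V',\xi,\xi'),\qquad V(0)=V(d)=0 .
\]
By rescaling, $\ell\mathcal N$ is bounded in $C^4$ as a function of $(V/\ell,V',\xi,\xi')$ near the origin. For $\xi=\xi'=0$ it vanishes to second order at $V=V'=0$. Any derivative involving $\xi$ or $\xi'$ is $\cO(\rho^{-6\epsilon})$, since $\rho^{1-7\epsilon}/\ell=\rho^{-6\epsilon}$.

Thus $\mathcal N$ defines a map, bounded in $C^3$, from a fixed neighborhood of the origin for the norm $\|V\|_1+|\xi|+|\xi'|$ to the space with norm $\|\cdot\|_0$. This map and its derivative in $V$ vanish at the origin. By the claim and the implicit function theorem, the solution $V$ has uniformly bounded derivatives in $(\xi,\xi')$ up to order three. The unit tangent of the geodesic at its endpoint is $\nabla_xd$. Hence
\[
|\nabla_x^j\nabla_y^kd|\le C\rho_x^{-(1-7\epsilon)(j-1)}\rho_y^{-(1-7\epsilon)k},\qquad j\ge1,\quad j+k\le4,
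\]
and the same holds with $x$ and $y$ exchanged. This gives the bounds in (iii) with $d$ in place of $\psi_1$. The other terms in the derivatives of $F(d)$ contain a factor $F''$, $F'''$ or $F''''$, and are $\cO(\lambda d^{-2})=\cO(\lambda\max(\ell_x,\ell_y)^{-2})$. This proves (iii), and the bound on $\nabla\psi_1$ and $\nabla^2\psi_1$ for $d\ge\ell_y$. \qed

\begin{thebibliography}{99}

\bibitem{APS} G. S. Alberti, R. Petit, S. Sanna, \emph{A convex lifting approach for the Calder\'on problem}, preprint, 2025.

\bibitem{ARRV} G. Alessandrini, L. Rondi, E. Rosset, S. Vessella, \emph{The stability for the Cauchy problem for elliptic equations}, Inverse Problems \textbf{25} (2009).

\bibitem{BBE} L. Baudouin, M. de Buhan, S. Ervedoza, \emph{Global Carleman estimates for waves and applications}, Comm. Partial Differential Equations \textbf{38} (2013).

\bibitem{Belishev} M. Belishev, \emph{The Calder\'on problem for two-dimensional manifolds by the BC-method}, SIAM J. Math. Anal. \textbf{35} (2003).

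\bibitem{Berndtsson} B. Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. \textbf{169} (2009).

\bibitem{CSV} E. Cand\`es, T. Strohmer, V. Voroninski, \emph{PhaseLift: exact and stable signal recovery from magnitude measurements via convex programming}, Comm. Pure Appl. Math. \textbf{66} (2013).

\bibitem{CO} C. C\^arstea, L. Oksanen, \emph{Formal proof of an anisotropic Calder\'on uniqueness theorem}, arXiv:2611.10537.

\bibitem{DKSU} D. Dos Santos Ferreira, C. Kenig, M. Salo, G. Uhlmann, \emph{Limiting Carleman weights and anisotropic inverse problems}, Invent. Math. \textbf{178} (2009).

\bibitem{DKLS} D. Dos Santos Ferreira, Y. Kurylev, M. Lassas, M. Salo, \emph{The Calder\'on problem in transversally anisotropic geometries}, J. Eur. Math. Soc. \textbf{18} (2016).

\bibitem{FKOU} A. Feizmohammadi, K. Krupchyk, L. Oksanen, G. Uhlmann, \emph{Reconstruction in the Calder\'on problem on conformally transversally anisotropic manifolds}, J. Funct. Anal. \textbf{281} (2021).

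\bibitem{GL} N. Garofalo, F.-H. Lin, \emph{Monotonicity properties of variational integrals, $A_p$ weights and unique continuation}, Indiana Univ. Math. J. \textbf{35} (1986).

\bibitem{Harrach} B. Harrach, \emph{The Calder\'on problem with finitely many unknowns is equivalent to convex semidefinite optimization}, SIAM J. Math. Anal. \textbf{55} (2023).

\bibitem{KSU} C. Kenig, M. Salo, G. Uhlmann, \emph{Reconstructions from boundary measurements on admissible manifolds}, Inverse Probl. Imaging \textbf{5} (2011).

\bibitem{KLZ} M. Klibanov, J. Li, W. Zhang, \emph{Convexification of electrical impedance tomography with restricted Dirichlet-to-Neumann map data}, Inverse Problems \textbf{35} (2019).

\bibitem{LLS} M. Lassas, T. Liimatainen, M. Salo, \emph{The Poisson embedding approach to the Calder\'on problem}, Math. Ann. \textbf{377} (2020).

\bibitem{LTU} M. Lassas, M. Taylor, G. Uhlmann, \emph{The Dirichlet-to-Neumann map for complete Riemannian manifolds with boundary}, Comm. Anal. Geom. \textbf{11} (2003).

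\bibitem{LU} M. Lassas, G. Uhlmann, \emph{On determining a Riemannian manifold from the Dirichlet-to-Neumann map}, Ann. Sci. \'Ecole Norm. Sup. \textbf{34} (2001).

\bibitem{LeeU} J. Lee, G. Uhlmann, \emph{Determining anisotropic real-analytic conductivities by boundary measurements}, Comm. Pure Appl. Math. \textbf{42} (1989).

\bibitem{Lin} Y.-H. Lin, \emph{The anisotropic Calder\'on problem: rigidity near the Euclidean metric}, arXiv:2609.17261.

\bibitem{LS} T. Lyche, L. Schumaker, \emph{Local spline approximation methods}, J. Approx. Theory \textbf{15} (1975).

\bibitem{MS} S. Mu\~noz-Thon, P. Stefanov, \emph{Local rigidity of conformally Euclidean metrics for the anisotropic Calder\'on problem}, arXiv:2609.13400.

\bibitem{Nachman} A. Nachman, \emph{Reconstructions from boundary measurements}, Ann. of Math. \textbf{128} (1988).

\bibitem{NS} A. Nachman, B. Street, \emph{Reconstruction in the Calder\'on problem with partial data}, Comm. Partial Differential Equations \textbf{35} (2010).

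\bibitem{Novikov} R. Novikov, \emph{A multidimensional inverse spectral problem for the equation $-\Delta\psi+(v(x)-Eu(x))\psi=0$}, Funct. Anal. Appl. \textbf{22} (1988).

\bibitem{OAI} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, 2026, \url{github.com/openai/math}.

\bibitem{SCII} E. Somersalo, M. Cheney, D. Isaacson, E. Isaacson, \emph{Layer stripping: a direct numerical method for impedance imaging}, Inverse Problems \textbf{7} (1991).

\end{thebibliography}

\end{document}
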